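\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sgn}{\operatorname{sgn}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Non-existence of the semiclassical limit for the one-dimensional\\
Schr\"odinger--Poisson equation with smooth data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study pure states of the repulsive Schr\"odinger--Poisson equation on the line. Zhang, Zheng
and Mauser proved that their Wigner transforms converge, along subsequences, to weak solutions of
the Vlasov--Poisson equation. Which weak solution is selected has remained open. We show that there
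is no selection principle, even for smooth WKB data. A continuum of Wigner measures evolves from a
single $C^\infty$ monokinetic datum; all of them are obtained with the same phase and with
amplitudes converging in $C^\infty$. For a sum of two WKB states, with $C^\infty$ amplitudes and
phases independent of $\e$, the semiclassical limit need not exist: the position density has no weak
limit after a finite time. The equal-charge particle approximation of the first datum diverges as
well. The cause is an infinite chain of small reflections inside the beam, each of which suppresses
the next one.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The problem}

The wavefunction of a one-dimensional cloud of mutually repelling charges satisfies
\begin{equation}\label{eq:SP}
i\e\partial_t\psi^\e+\frac{\e^2}{2}\partial_x^2\psi^\e
+\frac12\big(|x|*|\psi^\e|^2\big)\psi^\e=0,\qquad \psi^\e(0)=\psi_0^\e .
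\end{equation}
The behaviour of its observables as $\e\to0$ is encoded in the Wigner transform
\[
W^\e[\psi](x,v)=\frac1{2\pi}\int_\R e^{-iv\xi}\,
\psi\Big(x+\frac{\e\xi}2\Big)\overline\psi\Big(x-\frac{\e\xi}2\Big)\,d\xi .
\]
Its weak limits are nonnegative, and are called Wigner measures \cite{LP}. Formally they solve
the Vlasov--Poisson equation
\begin{equation}\label{eq:VP}
\partial_tf+v\partial_xf+E\,\partial_vf=0,\qquad
E=\tfrac12\sgn*\rho,\qquad \rho=\int f\,dv .
\end{equation}

Zhang, Zheng and Mauser \cite{ZZM} justified this for pure states and for all times: a
subsequence of $W^\e[\psi^\e]$ converges to a weak solution of \eqref{eq:VP} in the sense of
\cite{ZM}. Such solutions are not unique. Majda, Majda and Zheng \cite{MMZ} found electron
sheets which collapse to a point charge and can then be continued in several ways. They also reported
computations in which different classical regularizations lead to different solutions.
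Since \eqref{eq:SP} is well posed, one may hope that it singles out the correct solution.
This raises two questions.
\begin{itemize}
\item[(Q1)] Does the initial Wigner measure determine the later ones?
\item[(Q2)] For data given by fixed smooth amplitudes and phases, does the limit exist without
passing to a subsequence?
\end{itemize}

The known cases are affirmative. They include WKB data before the first singularity \cite{Zh},
and WKB data for which no singularity forms \cite{LT}. Solutions of \eqref{eq:VP} with bounded
density are stable among measure solutions \cite{Ha}. For the opposite sign of the coupling,
Athanassoulis \cite{Ath} identified the limit for every single wavepacket; that paper is our
starting point. Beyond singularities, the selection problem was studied numerically in \cite{JLY}.
For the integrable defocusing cubic equation, dispersion does produce a definite weak limit after
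wave breaking, for a class of data treated in \cite{JLM}.

Wigner measures are known to lose their predictive power in other settings, such as rough external
potentials \cite{AP} and the examples surveyed in \cite{CFMS}. Non-uniqueness has also been proved
recently for \eqref{eq:VP} with forcing \cite{Ia}, and for the three-dimensional system
\cite{3D}. To our knowledge, none of these results decides (Q1) or (Q2).

Here we answer both questions in the negative, with $C^\infty$ data and without forcing or
external potential. The results are stated in Section \ref{sec:main} and proved in Section
\ref{sec:proofs}. Sections \ref{sec:WM} and \ref{sec:back} contain the supporting material.

\subsection{Notations and Definitions}\label{sec:not}

Time ranges over $[0,2]$, and $\|\cdot\|$ is the norm of $L^2(\R)$. We do not normalize the mass,
which can be changed by dilating $x$ and rescaling $\e$. A family
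$\psi_0^\e\in C_c^\infty(\R)$, $0<\e\le1$, is \emph{admissible} if
\begin{equation}\label{eq:adm}
\sup_\e\big(\|\psi_0^\e\|+\|x\psi_0^\e\|+\|\e\partial_x\psi_0^\e\|\big)<\infty .
\end{equation}
It \emph{has Wigner measure} $f_0$ if $W^\e[\psi_0^\e]\to f_0$ in distributions.

\begin{definition}\label{def:lag}
Let $\pi$ be a nonnegative measure of finite mass $M$ on $C^1([0,2])$. Let $f(t)$ and $\rho(t)$
be its images under $\gamma\mapsto(\gamma(t),\dot\gamma(t))$ and $\gamma\mapsto\gamma(t)$, and put
\[
E_-(t,x)=\rho(t)\big((-\infty,x)\big)-\frac M2,\qquad
E_+(t,x)=\rho(t)\big((-\infty,x]\big)-\frac M2 .
\]
We call $\pi$ a \emph{Lagrangian solution} with datum $f(0)$ if, for $\pi$-almost every
$\gamma$, the function $\dot\gamma$ is Lipschitz and
\begin{equation}\label{eq:incl}
E_-(t,\gamma(t))\le\ddot\gamma(t)\le E_+(t,\gamma(t))\qquad\text{for a.e. }t .
\end{equation}
\end{definition}

Point charges are allowed, and no particular value of the force is imposed on them. A \emph{path}
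is an element of the support of $\pi$, and its \emph{label} is $\gamma(0)$. Every path satisfies
\eqref{eq:incl}. Indeed, $E_-$ is lower and $E_+$ is upper semicontinuous in $x$, so the
time-integrated form of \eqref{eq:incl} is a closed condition.

We shall use data of the form
\begin{equation}\label{eq:beam}
f_0=\rho_0(x)\,\delta(v-S'(x))+d_0 .
\end{equation}
Here $S$ is smooth, $\rho_0\ge0$ is smooth and its support is a compact interval, and $d_0\ge0$ is
a measure, possibly zero, compactly supported in $\{v>S'(x)\}$. Paths issued from the two terms
are called \emph{beam paths} and \emph{dust paths}. The support of $\pi$ is compact, so every point of
$\operatorname{supp}\rho_0$ labels at least one beam path. A collection of beam paths is
\emph{ordered} at a given time if smaller labels have strictly smaller positions.

The \emph{formal flow} of the beam and its Jacobian are
\begin{equation}\label{eq:formal}
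X(t,y)=y+tS'(y)+\frac{t^2}2E_0(y),\qquad E_0(y)=\int_{-\infty}^y\rho_0-\frac M2,\qquad
J=\partial_yX=1+tS''+\frac{t^2}2\rho_0 .
\end{equation}

\section{Statement of the main results}\label{sec:main}

\subsection{Wigner measures for smooth WKB data}

The three theorems concern the same real functions $a\in C_c^\infty(\R)$ and $S\in C^\infty(\R)$,
given explicitly in Definition \ref{def:data}, and the same set of times
\[
\mathcal T=\{t_n:n\ge n_0\}\cup[3/2,2],\qquad t_n\downarrow1 .
\]

\begin{theorem}[No selection principle]\label{thm:1}
Let $f_0=a^2\,\delta(v-S')$.
\begin{itemize}
\item[(i)] For every admissible family with Wigner measure $f_0$ and every $t\in[0,1]$,
$W^\e[\psi^\e(t)]$ converges to the image of $a^2dy$ under $(X,\partial_tX)(t,\cdot)$.
This limit is monokinetic and has no point charge.
\item[(ii)] For every $t\in\mathcal T$ there are $g\in C_b(\R)$ and $c_0>0$ with the following
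property. For each $c\in(c_0,2c_0)$ there are real amplitudes $a^\e$, supported in
$\operatorname{supp}a$ and converging to $a$ in $C^\infty$, such that the solution of
\eqref{eq:SP} with $\psi_0^\e=a^\e e^{iS/\e}$ satisfies
\[
\int g\,|\psi^\e(t)|^2\,dx=c\qquad\text{for all small }\e .
\]
\end{itemize}
\end{theorem}

See Section \ref{sec:p1} for the proof. Passing to subsequences, we obtain a continuum of
semiclassical limits with the one datum $f_0$. They coincide up to time $1$, and no longer
interval has this property. Hence no criterion which assigns a single solution of \eqref{eq:VP} to
each datum can describe the semiclassical limit. The same phenomenon occurs when the
amplitudes are not allowed to depend on $\e$.

\begin{theorem}[No semiclassical limit]\label{thm:2}
There are real functions $b,\Phi\in C_c^\infty(\R)$, independent of $\e$, such that
\begin{equation}\label{eq:two}
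\psi_0^\e=a\,e^{iS/\e}+b\,e^{i(S+\Phi)/\e}
\end{equation}
has the Wigner measure $a^2\delta(v-S')+b^2\delta(v-S'-\Phi')$, while for every
$t\in\mathcal T$ neither $|\psi^\e(t)|^2$ nor $W^\e[\psi^\e(t)]$ converges in distributions as
$\e\to0$. More precisely, for some $g\in C_b(\R)$ the limit points of $\int g|\psi^\e(t)|^2dx$
contain an interval of positive length.
\end{theorem}

See Section \ref{sec:p2} for the proof. Thus the subsequence in the theorem of \cite{ZZM} cannot
be removed. Averaging in time does not help, because $|\psi^\e(t)|^2$ is weakly equicontinuous
in $t$.

The proof also applies to the particle approximation. Let $M=\int a^2$ and $m=M/P$, and define
$z_1<\dots<z_P$ by $\int_{-\infty}^{z_i}a^2=(i-\frac12)m$. Consider $C^{1,1}$ solutions of
\begin{equation}\label{eq:part}
\ddot x_i=\frac m2\sum_{k\ne i}\sgn(x_i-x_k),\qquad x_i(0)=z_i,\quad\dot x_i(0)=S'(z_i).
\end{equation}

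\begin{theorem}[No mean-field limit]\label{thm:3}
For any choice of solutions of \eqref{eq:part} and every $t\in\mathcal T$, the measures
$m\sum_i\delta_{x_i(t)}$ have no weak limit as $P\to\infty$.
\end{theorem}

See Section \ref{sec:p3} for the proof.

The pair $(a,S)$ can be taken arbitrarily close in $C^\infty$ to data which are subcritical in the
sense of \cite{ELT}, and so have global smooth solutions. On the other hand, the data are
special and not analytic, and the charge that distinguishes the limits is small, although
independent of $\e$. We do not decide whether the single WKB state $ae^{iS/\e}$ has a limit, and
we do not treat the attractive sign.

\subsection{Idea of the proofs}

\noindent\textbf{Step 1: Pass to trajectories.}
Every limit of Wigner transforms comes from a Lagrangian solution. By repulsion, the distance
between two paths is convex while it is positive, and any charge between them pushes them further
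apart. This gives one-sided estimates for \emph{all} Lagrangian solutions. We never need a
uniqueness theorem after the first singularity.

\smallskip\noindent\textbf{Step 2: Build a switch.}
We take a beam with $J\approx(T(y)-t)^2$, which comes to the verge of folding at label $y$ at time
$T(y)$. If the density is lowered slightly on a short window of labels, the beam folds there and
ejects charge towards larger labels. This resembles reflection at a virtual cathode \cite{BB}.
If a much smaller charge has crossed the window beforehand, the fold does not form.

\smallskip\noindent\textbf{Step 3: Chain the switches.}
We use windows of widths comparable to $\ell_n$, acting at times $T_n\downarrow1$, so that window
$n+1$ acts before window $n$. Window $n$ ejects a charge of order $\ell_n$. It is suppressed by a charge
$\gg\ell_n^2$ and is insensitive to a charge $\ll\ell_n^3$. With $\ell_{n+1}=\ell_n^{9/5}$ it
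responds to window $n+1$ and ignores window $n+2$. If the chain is cut at $n=N$, the outcome
therefore depends on the parity of $N$. Since $T$ is flat where the windows accumulate, the cut data
converge in $C^\infty$.

\smallskip\noindent\textbf{Step 4: Let $\e$ cut the chain.}
In \eqref{eq:two}, the second wave fills by interference those windows on which $|\Phi|\ll\e$.
On the earlier windows of the sequence it contributes only a negligible dust.

\smallskip
Infinite sequences of events whose truncations have different limits are known for transport
equations with rough fields \cite{DG,CCS}. Related devices are the accumulating collisions of
\cite{BN} and the infinite families of beams of \cite{3D}. In the present problem the chain has
to be produced by the self-consistent field of a smooth beam.

\section{Wigner measures and the Lagrangian framework}\label{sec:WM}

We need the following version of the compactness theorem of \cite{ZZM}. Its proof uses Theorem
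\ref{thm:wp} and Lemma \ref{lem:mor} below.

\begin{proposition}\label{prop:comp}
Let $\psi_0^\e$ be admissible, with Wigner measure $f_0$. Every sequence $\e\to0$ has a
subsequence along which, for all $t\in[0,2]$, $W^\e[\psi^\e(t)]\to f(t)$ in distributions and
$|\psi^\e(t)|^2\to\rho(t)$ narrowly. Here $f$ and $\rho$ come from a Lagrangian solution with datum
$f_0$.
\end{proposition}

\begin{proof}
Write $W^\e=W^\e[\psi^\e(t)]$, $\rho^\e=|\psi^\e|^2$, $V^\e=-\frac12|x|*\rho^\e$ and
$E^\e=-\partial_xV^\e$. The field $E^\e$ is uniformly bounded and $\partial_xE^\e=\rho^\e$.
If $\widehat\phi$ is the Fourier transform in $v$, the Cauchy--Schwarz inequality gives, as in
\cite{LP},
\begin{equation}\label{eq:A}
|\langle W^\e,\phi\rangle|\le C\int\sup_x|\widehat\phi(x,\xi)|\,d\xi .
\end{equation}
Moreover,
\[
\e^{-1}\big(V^\e(x+\e\xi/2)-V^\e(x-\e\xi/2)\big)
=-\xi E^\e(x)+O(\e\xi^2\|\rho^\e\|_\infty).
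\]
Hence, for $\phi\in C_c^\infty(\R^2)$,
\begin{equation}\label{eq:wig}
\frac d{dt}\langle W^\e,\phi\rangle
=\langle W^\e,v\partial_x\phi+E^\e\partial_v\phi\rangle+O(\e\|\rho^\e(t)\|_\infty).
\end{equation}
The difference quotient is also $O(|\xi|)$, so $\langle W^\e,\phi\rangle$ is uniformly Lipschitz
in $t$.

Let $h^\e$ be the convolution of $W^\e$ with the centered Gaussian of standard deviations
$\e^{5/6}$ in $x$ and $\e^{1/6}/2$ in $v$. Their product is $\e/2$, so $h^\e$ is a Husimi
function and is nonnegative. Its mass and second moments are bounded, by Theorem \ref{thm:wp}.
From \eqref{eq:A} we get $h^\e-W^\e\to0$ in distributions, uniformly in $t$, and
\[
|\langle h^\e-W^\e,E^\e\partial_v\phi\rangle|
\le C\big(\e^{1/3}+\e^{5/6}\|\rho^\e(t)\|_\infty\big).
\]
By Lemma \ref{lem:mor}, this error and the one in \eqref{eq:wig} tend to zero in $L^1(0,2)$.

Along a subsequence, $h^\e(t)$ therefore converges narrowly for every $t$ to a narrowly continuous
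$f(t)$, and $\rho^\e(t)$ converges narrowly to its marginal $\rho(t)$. We may also assume that
$E^\e h^\e\rightharpoonup\mathcal Ef$ with $\mathcal E(t,x,v)$ bounded. Then
\[
\partial_tf+v\partial_xf+\partial_v(\mathcal Ef)=0 .
\]
For $r>0$, monotonicity gives $E^\e(t,x)\le r^{-1}\int_x^{x+r}E^\e(t,\cdot)$. For each $t$ the
right side converges locally uniformly to $r^{-1}\int_x^{x+r}E_+(t,\cdot)$. Letting $\e\to0$ and
then $r\to0$, we find $\mathcal E\le E_+$ almost everywhere for $f\,dt$. Likewise
$\mathcal E\ge E_-$.

Finally we apply the superposition principle \cite[Theorem 8.2.1]{AGS}. It states that a narrowly
continuous solution of a continuity equation in the probability measures, with square integrable
velocity field, is the family of time marginals of a measure on integral curves of that field.
After normalizing the mass, we use it for the field $(v,\mathcal E)$ and obtain $\pi$.
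\end{proof}

\section{Background results}\label{sec:back}

\subsection{Background on the Schr\"odinger--Poisson equation}

\begin{theorem}[{\cite[Lemma 2.1]{ZZM}, \cite[Section 4.1]{Ath}}]\label{thm:wp}
For $\psi_0^\e\in C_c^\infty$, equation \eqref{eq:SP} has a unique global solution with
$\psi^\e\in H^1$ and $x\psi^\e\in L^2$. It conserves mass and propagates every Sobolev space
$H^k$. For an admissible family, the quantity in \eqref{eq:adm} stays bounded uniformly in
$t\in[0,2]$, by a constant depending only on its initial bound.
\end{theorem}

\begin{lemma}[Continuity at positive $\e$]\label{lem:cont}
Two solutions with the same $\e$ satisfy
\[
\|\psi(t)-\widetilde\psi(t)\|\le e^{K/\e}\|\psi(0)-\widetilde\psi(0)\|,\qquad0\le t\le2,
\]
where $K$ depends only on the bound \eqref{eq:adm} for their data. If an admissible family is
continuous from $\e\in(0,1]$ to $L^2$, then so is $\psi^\e(t)$.
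\end{lemma}

\begin{proof}
The potentials satisfy
\[
|V-\widetilde V|(x)\le\frac12\int(|x|+|y|)\,|\psi-\widetilde\psi|\,(|\psi|+|\widetilde\psi|)\,dy
\le C(1+|x|)\|\psi-\widetilde\psi\| .
\]
Thus
$\frac d{dt}\|\psi-\widetilde\psi\|\le\e^{-1}\|(V-\widetilde V)\psi\|\le C\e^{-1}\|\psi-\widetilde\psi\|$.
If $\widetilde\psi$ has a nearby parameter $\widetilde\e$, the same computation has the additional
source $C_\e|\e-\widetilde\e|(\|\partial_x^2\psi\|+\|V\psi\|)$. Gronwall's lemma gives both claims.
\end{proof}

The next estimate is an interaction Morawetz inequality; compare \cite{PV}.

\begin{lemma}\label{lem:mor}
For an admissible family, $\int_0^2\|\,|\psi^\e(t)|^2\|_\infty\,dt\le C\e^{-2/3}$.
\end{lemma}

\begin{proof}
Put $\rho=|\psi^\e|^2$, $j=\operatorname{Im}(\overline{\psi^\e}\,\e\partial_x\psi^\e)$,
$E=\frac12\sgn*\rho$ and $\Pi=|\e\partial_x\psi^\e|^2-\frac{\e^2}4\partial_x^2\rho$. Then
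$\partial_tj+\partial_x\Pi=\rho E$, $\partial_xE=\rho$ and $\partial_tE=-j$. Since
$j^2\le\rho|\e\partial_x\psi^\e|^2$,
\[
\frac d{dt}\int jE\,dx=\int(\rho\Pi-j^2+\rho E^2)\,dx\ge\frac{\e^2}4\|\partial_x\rho\|^2 .
\]
The integral $\int jE$ is bounded, so $\int_0^2\|\partial_x\rho\|^2dt\le C\e^{-2}$. Conclude with
$\|\rho\|_\infty^3\le C\|\rho\|_{L^1}\|\partial_x\rho\|^2$.
\end{proof}

\subsection{Inequalities for pairs of paths}

Fix a Lagrangian solution with a datum of the form \eqref{eq:beam}. For two paths put
$G=\gamma'-\gamma$. By \eqref{eq:incl},
\begin{equation}\label{eq:conv}
\ddot G(t)\ge\rho(t)\big((\gamma(t),\gamma'(t))\big)\ge0\qquad\text{for a.e. $t$ with }G(t)>0 .
\end{equation}
We say that the paths are \emph{separating} at a time at which $G>0$ and $\dot G\ge0$. By
\eqref{eq:conv}, they never meet afterwards.

\begin{lemma}[Persistence of order]\label{lem:order}
Let $I$ be an interval of beam labels. Let $\widetilde J(t,y)$ be a quadratic polynomial in $t$, with
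bounded measurable coefficients and $\partial_t^2\widetilde J=\rho_0$. Suppose that $\widetilde J$ has
a positive lower bound on $[s_0,s_1]\times I'$ for every compact $I'\subset I$. If
\begin{equation}\label{eq:G}
G(t)\ge\int_y^{y'}\widetilde J(t,\cdot),\qquad
\dot G(t)\ge\int_y^{y'}\partial_t\widetilde J(t,\cdot)
\end{equation}
holds at $t=s_0$ for all pairs of beam paths with labels $y<y'$ in $I$, then it holds for them on
$[s_0,s_1]$. In particular, these paths stay ordered.
\end{lemma}

\begin{proof}
We may assume that $I$ is compact, $\widetilde J\ge c>0$ and $|\partial_t\widetilde J|\le C$. If
\eqref{eq:G} holds at time $t$, convexity gives $G(t+h)\ge(c-Ch)(y'-y)>0$ for $0\le h\le c/(2C)$.
All the paths are therefore ordered on this time interval. Those with labels in $(y,y')$ lie between
$\gamma$ and $\gamma'$, so \eqref{eq:conv} gives
$\ddot G\ge\int_y^{y'}\rho_0=\int_y^{y'}\partial_t^2\widetilde J$. This propagates \eqref{eq:G} over a
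time step of fixed length, and we iterate.
\end{proof}

At $t=0$, \eqref{eq:G} holds with equality for $\widetilde J=J$.

\subsection{Computations for the initial data}\label{sec:data}

\begin{definition}\label{def:data}
Put $R=1/10$, $w=e^{-10}/2000$ and $\eta=w/40$. Fix a smooth function $0\le\zeta\le1$ which equals
$1$ on $[-R,R]$ and is positive exactly on $(-R-\eta,R+\eta)$. Fix $\chi\in C_c^\infty((-1/10,0))$
with $0\le\chi\le16$ and $\int\chi=1$. Let
\[
\theta(y)=\sgn(y)e^{-1/|y|},\qquad T=1+\theta,\qquad\beta=\zeta/T,\qquad
S''=-2\beta,\quad S(0)=S'(0)=0,
\]
and
\[
y_n=2^{-n},\qquad\theta_n=\theta(y_n)=e^{-2^n},\qquad\ell_n=e^{-(9/5)^n},\qquad
\tau_n=\theta'(y_n)\ell_n=4^n\theta_n\ell_n .
\]
For a large integer $n_0$ and $n_0-1\le N\le\infty$, set
\[
\sigma_N(y)=\theta_{n_0}\theta(y)^4-\sum_{n=n_0}^N\tau_n^2\,\chi\Big(\frac{y-y_n}{\ell_n}\Big),
\qquad a_N=\beta\sqrt{2(1+\sigma_N)} .
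\]
Finally, $a=a_\infty$, $b_n=a_{n-1}-a_n$ and $b=\sum_{n\ge n_0}b_n$.
\end{definition}

From now on, $o(\cdot)$ refers to $n\to\infty$. It is uniform in $n_0\le n$, in $N$, and in the
solutions considered, as are the constants $c,C>0$. We take $n_0$ so large that the finitely many
smallness conditions below hold for all $n\ge n_0$. For each $k>0$,
\begin{equation}\label{eq:scales}
4^n\ell_n^k=o(1),\qquad\theta_{n-1}=o(\ell_n^k),\qquad
\ell_{n+1}=\ell_n^{1.8},\qquad\ell_{n+2}=\ell_n^{3.24},\qquad\theta_{n+1}=\theta_n^2 .
\end{equation}

The $n$th \emph{window} is $I_n=[y_n^-,y_n]$, where $y_n^-=y_n-\ell_n/10$. We also put
\[
H_n=[y_n-\sqrt{\ell_n},\,y_n+\sqrt{\ell_n}],\qquad T_n=1+\theta_n,\qquad
t_n=T_n-5\tau_n,\qquad t_n'=1+\tfrac34\theta_n
\]
for $n\ge n_0$, with the convention $t_{n_0-1}=2$. Then $1<T_{n+1}<t_n'<t_n<T_n$.

For finite $N\ge n_0$ we consider the data
\begin{equation}\label{eq:fN}
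f_0^N=a_N^2\,\delta(v-S')+\kappa\sum_{n=n_0}^Nb_n^2\,\delta(v-S'-\nu_n),
\qquad\kappa\in\{0,1\},\quad0<\nu_n\le1 .
\end{equation}
They have the form \eqref{eq:beam} with $\rho_0=a_N^2$, and
\begin{equation}\label{eq:J}
J=(1-t\beta)^2+\sigma_Nt^2\beta^2,\qquad\text{so that}\qquad
J=\frac{(T-t)^2+\sigma_Nt^2}{T^2}\quad\text{on }[-R,R].
\end{equation}
We have $\rho_0\le3$ and $J\le2$.

\begin{lemma}\label{lem:data}
\begin{itemize}
\item[(a)] $a,b\in C_c^\infty$, $a_N\to a$ in $C^\infty$, and $b_n$ is supported in $I_n$.
For $y>0$, both $\sigma_N$ and $b^2$ are bounded above by the increasing function
$\omega(y)=\theta(y)^2\min(\theta(y),\theta_{n_0})$.
\item[(b)] On $H_n$ we have $\theta=(1+o(1))\theta_n$, $\theta'=(1+o(1))\tau_n/\ell_n$,
$\rho_0=2+o(1)$ and $|\sigma_N|\le C\tau_n^2$. If $n\le N$, $y=y_n+\ell_n\alpha$ and
$t=T_n+\tau_ns$ with $\alpha,s$ bounded, then
\begin{equation}\label{eq:local}
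J=\tau_n^2\big((s-\alpha)^2-\chi(\alpha)+o(1)\big),\qquad
\partial_tJ=\tau_n\big(2(s-\alpha)+o(1)\big).
\end{equation}
\item[(c)] $J(t,y)>0$ in each of three cases: if $t<1$; if $y>y_{n+1}$ and $t\le t_n$; if
$y\notin\{0\}\cup\bigcup_{n=n_0}^NI_n$.
\end{itemize}
\end{lemma}

\begin{proof}
The $n$th term of $\sigma_N$ has $C^k$ norm at most $C_k16^n\theta_n^2\ell_n^{2-k}$, which is
summable by \eqref{eq:scales}. Since $\theta'=\theta/y^2$ and $4^n\sqrt{\ell_n}=o(1)$, both $\theta$
and $\theta'$ vary by a factor $1+o(1)$ on $H_n$. Also $b_n^2\le C\tau_n^4=o(\theta_n^3)$ and
$\theta_n^4=o(\tau_n^2)$. With \eqref{eq:J}, this proves (a) and (b).

Outside the windows and the origin, $\sigma_N>0$ and hence $J>0$. At the origin $J=(1-t)^2$. On $I_n$,
for $t\le t_n$, we have $(T-t)^2\ge(4.9^2-o(1))\tau_n^2$ and $\sigma_Nt^2\ge-(16+o(1))\tau_n^2$.
This proves (c).
\end{proof}

The same estimate shows that $a\to\sqrt2\beta$ in $C^\infty$ as $n_0\to\infty$. For $r>1$ the amplitude
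$r\sqrt2\beta$ gives $J>0$ everywhere. This justifies the remark on subcritical data in Section
\ref{sec:main}.

\section{Proof of the main results}\label{sec:proofs}

All three theorems rest on the next proposition, which is proved in Section \ref{sec:engine}.

\begin{proposition}[Dependence on parity]\label{prop:parity}
Let $n_0\le N<\infty$. Every Lagrangian solution with datum $f_0^N$ has the following properties.
\begin{itemize}
\item[(a)] Let $n_0\le n\le N$ and $\lambda_n=\ell_n^{2.9}\theta_n^2$. Then
\[
\begin{aligned}
\rho(t_n)\big(\{|x-X(t_n,y_n)|\le\lambda_n\}\big)&\ge\ell_n&&\text{if $N-n$ is even},\\
\rho(t_n)\big(\{|x-X(t_n,y_n)|\le4\lambda_n\}\big)&=o(\ell_n)&&\text{if $N-n$ is odd}.
\end{aligned}
\]
\item[(b)] Let $t\in[3/2,2]$ and $n=n_0$. Then
\[
\begin{aligned}
\rho(t)\big(\{x\ge X(t,R)+w/6\}\big)&\ge\ell_n/10&&\text{if $N-n$ is even},\\
\rho(t)\big(\{x\ge X(t,R)+w/10\}\big)&=o(\ell_n)&&\text{if $N-n$ is odd}.
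\end{aligned}
\]
\end{itemize}
\end{proposition}

\begin{corollary}\label{cor:obs}
Fix $\kappa\in\{0,1\}$ and $t\in\mathcal T$. Put $c_0=\ell_n/20$, where $t=t_n$, or $n=n_0$ if
$t\ge3/2$. There is a continuous function $0\le g\le1$ such that, for all $N\ge n$, all $(\nu_m)$
and all Lagrangian solutions with datum $f_0^N$,
\begin{equation}\label{eq:obs}
\int g\,d\rho(t)\ge2c_0\quad\text{if $N-n$ is even},\qquad
\int g\,d\rho(t)\le c_0\quad\text{if $N-n$ is odd}.
\end{equation}
For $t\in[3/2,2]$, the function $g$ can be taken jointly Lipschitz in $(t,x)$.
\end{corollary}

\begin{proof}
The formal flow does not depend on $(\nu_m)$. For $N\ge n$ it differs from its limit $X_\infty$
by at most $C\sum_{m>n}\tau_m^2=o(\lambda_n)$. If $t=t_n$, take $g=1$ within distance $2\lambda_n$ of
$X_\infty(t_n,y_n)$, and $g=0$ beyond distance $3\lambda_n$. If $t\ge3/2$, let $g$ rise linearly from
$0$ to $1$ between $X_\infty(t,R)+w/9$ and $X_\infty(t,R)+w/7$.
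\end{proof}

\subsection{Proof of Theorem \ref{thm:1}}\label{sec:p1}

Consider a Lagrangian solution with datum $f_0$. Lemmas \ref{lem:order} and \ref{lem:data}(c) give
\eqref{eq:G} with $\widetilde J=J$ for $t<1$, and by continuity for $t=1$. As $J(1,y)>0$ for
$y\ne0$, all paths are ordered on $[0,1]$. There is then no point charge, and \eqref{eq:incl} reads
$\ddot\gamma=E_0(y)$, where $y$ is the label. Thus $\gamma=X(\cdot,y)$ on $[0,1]$, and (i) follows from
Proposition \ref{prop:comp}.

For (ii), take $g$, $c_0$ and $n$ from Corollary \ref{cor:obs} with $\kappa=0$. The family
$a_Ne^{iS/\e}$ has Wigner measure $f_0^N$. Let $N-n\ge0$ be even. By Proposition \ref{prop:comp} and
\eqref{eq:obs}, there is $\e_N>0$ such that for $\e\le\e_N$ the number $\int g|\psi^\e(t)|^2$ is larger
than $c$ for the amplitude $a_N$, and smaller than $c$ for the amplitude $a_{N+1}$. By Lemma
\ref{lem:cont}, it equals $c$ for some convex combination of the two.

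We may assume that $\e_N$ decreases strictly to zero. For $\e_{N+2}<\e\le\e_N$, let $a^\e$ be that convex
combination. Then $a^\e\to a$ in $C^\infty$, by Lemma \ref{lem:data}(a). \qed

\subsection{Proof of Theorem \ref{thm:2}}\label{sec:p2}

Choose smooth functions $\Phi_n$, supported in the disjoint intervals $H_n$, with $\Phi_n(x)=x$ on
$I_n$. We take
\[
\Phi=\sum_{n\ge n_0}\nu_n\Phi_n,\qquad0<\nu_n\le1,\qquad\nu_n\|\Phi_n\|_{C^n}\le2^{-n}.
\]
Then $\Phi\in C_c^\infty$. The cross terms in the Wigner transform of \eqref{eq:two}, tested against
$\phi$, equal
\[
2\sum_n\int a\,b_n\cos(\nu_nx/\e)\,\phi(x,S'+\nu_n/2)\,dx
\]
up to an error which vanishes with $\e$. The sum tends to zero by the Riemann--Lebesgue lemma and
dominated convergence. This identifies the initial Wigner measure. In the same way,
\[
\psi_{0,N}^\e=\Big(a_N+\sum_{n=n_0}^Nb_ne^{i\nu_nx/\e}\Big)e^{iS/\e}
\]
has Wigner measure $f_0^N$ with $\kappa=1$. All these families satisfy \eqref{eq:adm} with a common
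bound. Since $a_N=a+\sum_{n>N}b_n$,
\begin{equation}\label{eq:tail}
\|\psi_0^\e-\psi_{0,N}^\e\|\le\frac{\|b\|}\e\,\sup_{n>N}\nu_n .
\end{equation}

We choose the $\nu_n$ inductively. Suppose that $\nu_{n_0},\dots,\nu_N$ are fixed. They determine
$\psi_{0,N}^\e$. By Proposition \ref{prop:comp} there is $\e_N\le1/N$ such that the solution with
datum $\psi_{0,N}^{\e_N}$ satisfies \eqref{eq:obs}, up to an error $1/N$, at the times
$t_{n_0},\dots,t_N$ and at all $t\in[3/2,2]$. For the latter times we use that
$\int g|\psi^\e(t)|^2$ is uniformly Lipschitz in $t$, because the current is bounded in $L^1$. We now require
\[
\nu_n\le N^{-1}\e_N\,e^{-K/\e_N}\qquad\text{for all }n>N .
\]
Each $\nu_n$ is subject to finitely many conditions, so the induction can be continued.

By \eqref{eq:tail} and Lemma \ref{lem:cont}, the solution with datum $\psi_0^{\e_N}$ satisfies
\eqref{eq:obs} up to $C/N$. Hence, for every $t\in\mathcal T$,
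\[
\liminf_{\e\to0}\int g|\psi^\e(t)|^2\le c_0<2c_0\le\limsup_{\e\to0}\int g|\psi^\e(t)|^2 .
\]
The integral is continuous in $\e>0$, so every point of $[c_0,2c_0]$ is a limit point. By Proposition
\ref{prop:comp}, this excludes convergence of $|\psi^\e(t)|^2$ and of $W^\e[\psi^\e(t)]$ in
distributions. \qed

\subsection{Proof of Theorem \ref{thm:3}}\label{sec:p3}

This proof is best read after Section \ref{sec:engine}. Fix $N\ge n_0$ and take
$P=\lceil\ell_N^{-3/2}\rceil$. Then $\ell_{N+1}=o(m)$, and $m=o(\ell_n)$ for $n\le N$. Use the formal
flow of $\rho_0=a^2$, and give the $i$th particle the label $z_i$. We claim that Proposition
\ref{prop:parity} holds for the particles, with this $N$. The theorem then follows from
\eqref{eq:obs}. The proof in Section \ref{sec:engine} needs three changes.

First, the force identities have exact discrete versions. If particles $i,\dots,k$ are ordered, then
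$\ddot x_k-\ddot x_i$ is at least $(k-i)m=\int_{z_i}^{z_k}\rho_0$ plus the mass of any other particles
between them. Also $\ddot x_i=E_0(z_i)$, up to a correction in $[-m,0]$ for each particle of smaller
index which is not to its left, and in $[0,m]$ for each particle of larger index which is not to its
right. In particular, Lemma \ref{lem:order} holds as soon as $\widetilde J$ has a positive integral over
each cell $[z_i,z_{i+1}]$.

Second, the windows beyond $N$ have no effect. Consider a cell to the left of $y_N^-$ which meets some
window, and let $k>N$ be the smallest index of such a window. The negative terms of $\sigma_\infty$
lower the integral of $J$ over the cell by at most $C\ell_k\tau_k^2$. The cell has length at least
$m/3$, so it contains a subinterval of $H_k$ of length $L\ell_k$, where $L$ is a large fixed constant.
On that subinterval $\int(1-t/T)^2\ge cL^3\ell_k\tau_k^2$ for every $t$. Thus $J$ has a positive
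integral over every cell to the left of $y_N^-$, and the particles with labels below $y_N^-$ are ordered
on $[0,2]$. This replaces the argument at the origin in Lemma \ref{lem:reg}.

Third, a prescribed label in $[-R,R]$ is replaced by a particle label within distance $Cm$, and $H_n$ by
the convex hull of the labels it contains. Counting the particles in an interval of labels produces an
error of at most $m$ in mass. These errors are $o(\ell_n)$, and are absorbed by the remainders already
present. \qed

\subsection{The ejection and inhibition estimates}\label{sec:engine}

Fix $N<\infty$ and a Lagrangian solution with datum $f_0^N$. Call window $m$ \emph{quiet} if the beam
paths with labels in $(y_{m+1},y_{m-1}^-)$ are ordered on $[0,2]$. Windows with $m>N$ are absent, and are
counted as quiet. Put
\[
\mathcal Z_n=\{0\}\cup\bigcup_{m>n,\ m\text{ not quiet}}[y_m-12\ell_m,\,y_m],\qquad
\mu_n=\int_{\mathcal Z_n}\rho_0 .
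\]
Then
\begin{equation}\label{eq:mu}
\mu_n\le C\ell_{n+1},\qquad\text{and}\qquad\mu_n\le C\ell_{n+2}\ \text{ if window $n+1$ is quiet}.
\end{equation}

\begin{lemma}[Few paths can be out of order]\label{lem:reg}
Let $n_0-1\le n\le N$, and let $\gamma$ be a beam path with label $y>y_{n+1}$.
\begin{itemize}
\item[(i)] The inequalities \eqref{eq:G} hold with $\widetilde J=J$ for all beam paths on $[0,1]$, and
for those with labels above $y_{n+1}$ on $[0,t_n]$.
\item[(ii)] On $[0,t_n]$, $\gamma$ is to the right of all beam paths with labels in
$(-\infty,y)\setminus\mathcal Z_n$. If $y<y_n^-$, this holds on $[0,2]$.
\item[(iii)] On $[0,t_n]$, $\gamma$ is to the left of all beam and dust paths with labels above $y$.
\item[(iv)] For a.e.\ $t\le t_n$,
\begin{equation}\label{eq:force}
E_0(y)-\mu_n\mathbf 1_{\{t>1\}}\le\ddot\gamma(t)\le E_0(y)+\omega(y).
\end{equation}
If $y<y_n^-$, the lower bound holds on $[0,2]$.
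\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from Lemmas \ref{lem:order} and \ref{lem:data}(c). Remove the origin and the windows
from the set of labels. The same lemmas show that each remaining component is ordered on $[0,2]$. We
compare neighbouring components.

For $-R\le z<0$ we have $\partial_tJ(1,z)=2(\sigma_N-\theta)/T^2>0$. By (i), beam paths with labels
$z$ and $z'$ are therefore separating at time $1$ whenever $z'>0$ is small enough. So the two components
adjacent to the origin are jointly ordered on $[0,2]$.

At window $m$, take the labels $y_m-12\ell_m$ and $y_m+\alpha\ell_m$, with $0<\alpha\le1$. By (i) and
\eqref{eq:local}, $G(t_m)>0$ and
\[
\dot G(t_m)\ge\ell_m\tau_m\Big(\int_{-12}^\alpha2(-5-\alpha')\,d\alpha'+o(1)\Big)
=\ell_m\tau_m\big((\alpha+12)(2-\alpha)+o(1)\big)>0 .
\]
These paths never meet. Hence the two components adjacent to $I_m$ are jointly ordered once the labels in
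$[y_m-12\ell_m,y_m]$ are removed. If the window is quiet, nothing has to be removed. By transitivity,
the beam paths with labels in $(-\infty,y_n^-)\setminus\mathcal Z_n$ are ordered on $[0,2]$. Together with
(i), this gives (ii).

For beam paths, (iii) is contained in (i). A dust path with label $y'>y$ is separating at time $0$ from
a beam path with label $y''\in(y,y')$ close enough to $y'$. That beam path is to the right of $\gamma$ on
$[0,t_n]$, which proves (iii).

Part (iv) follows from \eqref{eq:incl} and (i)--(iii), because the dust with labels at most $y$ has mass
at most $\omega(y)$.
\end{proof}

We next show that an undisturbed window ejects the paths with labels in
\[
P_n=[y_n-\ell_n/5,\ y_n^-),\qquad\int_{P_n}\rho_0\ge\ell_n/10 .
\]
We compare them with an explicit barrier $B$. Define
\[
X_*(t,y)=X(t,y_n)+\int_{y_n}^y\Big(1-\frac tT\Big)^2,\qquad
T(q(t))=T_n+\tau_n+\tfrac32(t-T_n),\qquad B(t)=X_*(t,q(t)).
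\]
These are used for $T_n\le t\le t^*$. Here $t^*=t_{n-1}'$ if $n>n_0$, while for $n=n_0$ it is defined by
$q(t^*)=R$. In both cases $t^*<t_{n-1}$ and $q\le R$.

\begin{lemma}[Ejection]\label{lem:eject}
Let $n_0\le n\le N$, and suppose that window $n+1$ is quiet. Every beam path $\gamma$ with label in $P_n$
satisfies $\gamma(t^*)\ge B(t^*)$ and $\dot\gamma(t^*)\ge\dot B(t^*)$. If $n>n_0$, then at time
$t_{n-1}'$ it is to the right of all beam paths with labels in $H_{n-1}$.
\end{lemma}

\begin{proof}
Write $\ell=\ell_n$, $\tau=\tau_n$, $h=t-T_n$ and $D=T(q)-t=\tau+h/2$.

\emph{The acceleration of the barrier.}
The quotient $D/\theta(q)=(\tau+h/2)/(\theta_n+\tau+3h/2)$ increases with $h$. Hence
\begin{equation}\label{eq:D}
\frac D{\theta'(q)}=\frac{q^2D}{\theta(q)}\ge\frac{y_n^2\tau}{\theta_n+\tau}=(1+o(1))\ell .
\end{equation}
Since $\dot q=3/(2\theta'(q))$,
\begin{equation}\label{eq:Bdot}
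\dot B=\partial_tX_*(t,q)+\frac{3D^2}{2T(q)^2\theta'(q)} .
\end{equation}
The function $T^2\theta'$ increases on $(0,R]$, $\dot D=1/2$, and
$\partial_t\partial_yX_*(t,q)=-2D/T(q)^2$. Differentiating again, and using \eqref{eq:D} and
$T(q)\le1+e^{-10}$, we get
\begin{equation}\label{eq:Bacc}
\ddot B\le\partial_t^2X_*(t,q)-\frac{3D}{T(q)^2\theta'(q)}+\frac{3D}{2T(q)^2\theta'(q)}
\le\partial_t^2X_*(t,q)-1.45\,\ell .
\end{equation}

\emph{The beam behind the barrier.}
Let $z\in(y_n,q-\ell^2]$. By \eqref{eq:force} with $n-1$ in place of $n$, and since
$\sigma_N\le\omega$, a beam path with label $z$ has position at most
\[
X(t,z)+2\omega(z)\le X_*(t,z)+6\omega(q).
\]
By \eqref{eq:D}, $T-t\ge D/2\ge\ell\theta(q)/4$ on $[q-\ell^2,q]$. Therefore
$X_*(t,z)\le B(t)-c\ell^4\theta(q)^2$. On the other hand,
$\min(\theta(q),\theta_{n_0})\le2\theta_{n-1}$, so $\omega(q)=o(\ell^4\theta(q)^2)$ by
\eqref{eq:scales}. We conclude that
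\begin{equation}\label{eq:behind}
\text{all beam paths with labels in $(y_n,q(t)-\ell^2]$ are to the left of $B(t)$.}
\end{equation}

\emph{The acceleration of $\gamma$.}
Let $y\in P_n$ be its label, and suppose that $\gamma(t)\ge B(t)$. By \eqref{eq:behind} and Lemma
\ref{lem:reg}(ii), all beam paths with labels below $q$ are to the left of $\gamma$, except possibly those
with labels in $\mathcal Z_n\cup[y,y_n]\cup[q-\ell^2,q]$. These have mass at most
$(\frac25+o(1))\ell$. The interval $(y_n,q)$ meets no window other than $I_{n-1}$, so
\[
E_0(q)-\partial_t^2X_*(t,q)=2\int_{y_n}^q\frac{\sigma_N}{T^2}\ge-2\tau_{n-1}^2=o(\ell).
\]
With \eqref{eq:incl} and \eqref{eq:Bacc}, it follows that $u=\gamma-B$ satisfies
\begin{equation}\label{eq:u}
\ddot u\ge\ell\qquad\text{for a.e. $t\in[T_n,t^*]$ with }u(t)\ge0 .
\end{equation}

\emph{The initial comparison.}
Write $y=y_n+\alpha\ell$, with $-1/5\le\alpha<-1/10$. By \eqref{eq:force} and \eqref{eq:mu},
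\[
\gamma(T_n)\ge X(T_n,y)-C\ell_{n+2}\theta_n^2,\qquad
\dot\gamma(T_n)\ge\partial_tX(T_n,y)-C\ell_{n+2}\theta_n .
\]
The errors are $o(\ell\tau^2)$ and $o(\ell\tau)$, because $\ell_{n+2}=\ell^{3.24}$. Integrating
\eqref{eq:local} over $[y,y_n]$, which contains the window, gives
\[
\gamma(T_n)-X(T_n,y_n)\ge\big(1-\tfrac13|\alpha|^3+o(1)\big)\ell\tau^2,\qquad
\dot\gamma(T_n)-\partial_tX(T_n,y_n)\ge\big(-\alpha^2+o(1)\big)\ell\tau .
\]
As $q(T_n)=y_n+(1+o(1))\ell$, the definition of $B$ and \eqref{eq:Bdot} give
\[
B(T_n)-X(T_n,y_n)=\big(\tfrac13+o(1)\big)\ell\tau^2,\qquad
\dot B(T_n)-\partial_tX(T_n,y_n)=\big(-1+\tfrac32+o(1)\big)\ell\tau .
\]
Thus $u(T_n)\ge\frac12\ell\tau^2$ and $\dot u(T_n)\ge-\frac35\ell\tau$. By \eqref{eq:u}, as long as
$u\ge0$,
\[
u\ge\ell\big(\tfrac12\tau^2-\tfrac35\tau h+\tfrac12h^2\big),\qquad
\dot u\ge\ell\big(h-\tfrac35\tau\big).
\]
The quadratic form is positive definite, so these bounds hold up to $t^*$. Since $t^*-T_n>\tau$, the first
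assertion follows.

If $n>n_0$, then $\theta(q(t^*)-\ell^2)=(\frac98+o(1))\theta_{n-1}$. By Lemma \ref{lem:data}(b),
$H_{n-1}\subset(y_n,q(t^*)-\ell^2]$. The second assertion follows from \eqref{eq:behind}.
\end{proof}

\begin{lemma}[Inhibition]\label{lem:inhib}
Let $n_0\le n<N$, and suppose that window $n+2$ is quiet. Then window $n$ is quiet, and beam paths with
labels $y<y'$ in $H_n$ satisfy
\begin{equation}\label{eq:spread}
G(t_n)\ge c\,\ell_{n+1}\theta_n^2\,(y'-y).
\end{equation}
\end{lemma}

\begin{proof}
Let $\gamma,\gamma'$ be two such paths, and let $p$ be a beam path with label in $P_{n+1}$. At time $1$,
$p$ is to the left of $\gamma$. At time $t_n'$ it is to the right of $\gamma'$, by Lemma \ref{lem:eject}.

On $[1,t_n']\times H_n$ we have $T-t\ge\theta_n/5$. Lemma \ref{lem:reg}(i) therefore gives
$G\ge c\theta_n^2(y'-y)$ on $[1,t_n']$. It also gives $\dot p(1)-\dot\gamma(1)\le C\theta_n$, since
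$\partial_tJ(1,\cdot)\ge-C\theta_n$ on $[0,y]$. Accelerations are bounded, so
$\dot p-\dot\gamma\le C\theta_n$ throughout $[1,t_n']$. Consequently $p$ spends a time at least
$c\theta_n(y'-y)$ strictly between $\gamma$ and $\gamma'$.

We now integrate \eqref{eq:conv} over $[1,t_n']$, counting both the paths $p$ and the beam paths with
labels in $(y,y')$. For some $c_1>0$,
\[
\dot G(t_n')\ge\int_y^{y'}\big(\partial_tJ(t_n',\cdot)+c_1\ell_{n+1}\theta_n\big).
\]
Any interval of labels in $(y_{n+1},y_{n-1}^-)$ can be split at the endpoints of $H_n$. With Lemma
\ref{lem:reg}(i), it follows that \eqref{eq:G} holds on this range of labels at time $t_n'$ for
\[
\widetilde J=J+c_1\ell_{n+1}\theta_n\,(t-t_n')\,\mathbf 1_{H_n}.
\]
For $t_n'\le t\le t_n$, and for labels outside $H_n$, we have $\widetilde J\ge J>0$. For $t\ge t_n$ and
labels in $H_n$,
\[
\widetilde J\ge\tfrac15c_1\ell_{n+1}\theta_n^2-C\tau_n^2\ge c\,\ell_{n+1}\theta_n^2,
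\]
because $\tau_n^2=16^n\ell_n^2\theta_n^2$ and $\ell_{n+1}=\ell_n^{1.8}$. Lemma \ref{lem:order} on
$[t_n',2]$ proves both assertions.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:parity}]
Window $N+1$ is quiet. By Lemma \ref{lem:inhib}, so are the windows $N-1,N-3,\dots$. Thus window $n+1$ is
quiet if $N-n$ is even. If $N-n$ is odd, window $n$ is quiet and \eqref{eq:spread} holds.

\smallskip
(a) Let $N-n$ be even. The beam paths with labels in $[y_n-\ell_n,y_n]$ have mass $(2+o(1))\ell_n$. By
\eqref{eq:local}, \eqref{eq:mu} and \eqref{eq:force}, their distance from $X(t_n,y_n)$ at time $t_n$ is at
most
\[
C\big(\ell_n\tau_n^2+\ell_{n+2}\theta_n^2+\theta_n^3\big)=o(\lambda_n).
\]

Let $N-n$ be odd, and put $\Lambda=\{|x-X(t_n,y_n)|\le4\lambda_n\}$. Take beam paths $\gamma^\pm$ with
labels $y_n\pm\sqrt{\ell_n}$. By Lemma \ref{lem:data}, their formal positions at time $t_n$ lie on either
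side of $X(t_n,y_n)$, at distance at least $c\ell_n^{3/2}\theta_n^2$. By \eqref{eq:force}, their actual
positions differ from these by at most $C\ell_n^{1.8}\theta_n^2$. So $\Lambda$ lies between
$\gamma^-(t_n)$ and $\gamma^+(t_n)$.

By Lemma \ref{lem:reg}(ii) and (iii), the paths in $\Lambda$ are beam paths with labels in $H_n$, apart
from a mass $\mu_n+C\theta_n^3=o(\ell_n)$. By \eqref{eq:spread}, those labels lie in an interval of length
at most $C\lambda_n/(\ell_{n+1}\theta_n^2)=C\ell_n^{1.1}$. This proves (a).

\smallskip
(b) Let $n=n_0$. Since $t_{n_0-1}=2$, \eqref{eq:force} shows that every beam path with label $z>y_n$
satisfies
\begin{equation}\label{eq:top}
\gamma(t)\le X(t,z)+o(1),\qquad0\le t\le2 .
\end{equation}

If $N-n$ is odd, these paths stay to the left of $X(t,R)+2\eta+o(1)<X(t,R)+w/10$. By Lemma
\ref{lem:reg}(ii), so do all other beam paths, apart from a mass $\mu_{n-1}\le C\ell_{n+1}$. The dust has
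mass at most $C\theta_n^3$. This gives the upper bound.

If $N-n$ is even, let $\gamma$ be a beam path with label in $P_n$, and put $u=\gamma-X(\cdot,R)$. At time
$t^*<1.1$ we have $q=R$ and $D\ge\theta(R)/4$. The last term in \eqref{eq:Bdot} is then at least
$\theta(R)R^2/20=w$. Also, $X-X_*$ and its time derivative are $o(1)$ at the label $R$. Lemma
\ref{lem:eject} therefore gives
\[
u(t^*)\ge-o(1),\qquad\dot u(t^*)\ge w-o(1).
\]
The constant $c_2=\min_{t\le2}\int_{R-\eta}^R(1-t/T)^2$ is positive and independent of $n_0$. As long as
$u\ge-c_2/2$, \eqref{eq:top} shows that the beam paths with labels in $(y_n,R-\eta]$ are to the left of
$\gamma$. With Lemma \ref{lem:reg}(ii), this gives $\ddot u\ge-3\eta-o(1)\ge-w/2$, and hence
\[
u(t)\ge\tfrac12w\,(t-t^*)-o(1).
\]
This bound keeps $u$ above $-c_2/2$, so it holds on all of $[t^*,2]$. For $t\ge3/2$ it gives
$u\ge w/5-o(1)\ge w/6$. The paths with labels in $P_n$ have mass at least $\ell_n/10$, which completes the
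proof.
\end{proof}

\end{document}
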